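\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\re}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vcd}{\mathrm{vcd}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cdim}{\mathrm{Confdim}}
\newcommand{\etop}{e^{\mathrm{top}}_{\mathbf{q}}(W)}

\title{$\ell^p$-cohomology of buildings of arbitrary Coxeter type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

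\begin{abstract}
Let $X$ be a thick, locally finite, regular building with infinite Weyl group $W$ of weighted growth rate $e_\q(W)$. We compute the unreduced $\ell^p$-cohomology of $X$ in every degree for $1<p<1+e_\q(W)^{-1}$, with no assumption on the type of $X$ or on its automorphisms. In degree $\vcd_\re(W)$, we show that one exponent, given by a variational formula on an apartment, separates non-vanishing of reduced cohomology from vanishing of unreduced cohomology. When $W$ is Gromov-hyperbolic and $\vcd_\re(W)=2$, this exponent is the conformal dimension of $\partial X$. These results extend a theorem of L\'opez Neumann on buildings whose apartments are pseudomanifolds.

\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 20E42, 20F55, 20F67, 20J06, 30L10.

\vspace*{2mm}\noindent Keywords and Phrases: $\ell^p$-cohomology, buildings, weak order, conformal dimension.
\end{abstract}

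\tableofcontents

\section{Introduction}

The $\ell^p$-cohomology groups of a uniformly contractible complex of bounded geometry are quasi-isometry invariants \cite{Gro}. For a building, one would like to read them from the Weyl group and the thickness.

Let $X$ be the Davis realization of a building of type $(W,S)$ whose $s$-panels have $q_s+1\geq 3$ chambers. For a reduced expression $w=s_1\cdots s_n$ put $q_w=q_{s_1}\cdots q_{s_n}$, and let
\[
e_\q(W)=\inf\Big\{t>0 \ \Big|\ \sum_{w\in W}q_w^{-t}<\infty\Big\}.
\]
The system $(W,S)$ is \emph{of type PM} if its nerve is an orientable, gallery connected pseudomanifold. In this case L\'opez Neumann \cite[Theorem 1.1]{LN} proved that $1+e_\q(W)^{-1}$ is the supremum of the $p$ for which the top reduced $\ell^p$-cohomology of $X$ is nonzero. For other types he proved non-vanishing in degree $\vcd_\re(W)$ below this exponent, and left the critical exponent open. His theorem thus concerns one degree, one class of Weyl groups, and reduced cohomology. We address these three restrictions.

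Our first result treats all degrees and all types. Let $K$ be the Davis chamber and $K^U$ the union of its mirrors indexed by $U\subseteq S$. A subset $T\subseteq S$ is \emph{spherical} if $W_T$ is finite. Let $A^T$ be the space of $\ell^p$ functions on chambers that are constant on $T$-residues, and let $A^{>T}=\sum_{V\supsetneq T}A^V$.

\begin{thm}[Theorem \ref{decomposition} below]\label{introA}
Let $1<p<1+e_\q(W)^{-1}$. For every spherical $T$, the subspace $A^{>T}$ is closed in $A^T$ and has a nonzero closed complement $\widehat A^T$. For every $k$ there is a topological isomorphism
\[
\ell^pH^k(X)\cong\bigoplus_{T\ \mathrm{spherical}}H^k(K,K^{S\setminus T};\re)\otimes\widehat A^T .
\]
In particular $\ell^pH^k(X)$ is Hausdorff, and it vanishes if and only if $H^k(W;\re W)$ does.
\end{thm}

The formula is modelled on the $\ell^2$ computations of Dymara--Januszkiewicz \cite{DJ} and Davis--Dymara--Januszkiewicz--Okun \cite{DDJO}, and on their analogue with compact supports \cite{DDJMO}. Earlier results for $p\neq2$ include degree one for Fuchsian buildings \cite{Bou00,BP} and vanishing theorems for groups with a BN-pair of large thickness \cite{Opp}.

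\begin{cor}
Suppose that the Davis complex of $W$ is an $n$-manifold. For $1<p<1+e_\q(W)^{-1}$, the space $\ell^pH^k(X)$ is zero if $k\neq n$, and is Hausdorff and nonzero if $k=n$. For a Euclidean building of dimension $n$ this holds for all $1<p<\infty$.
\end{cor}

For Bruhat--Tits buildings the last assertion is a form of Gromov's conjecture, for which we refer to \cite[Theorem 77]{BS} and \cite{BBBS}. Degree one for arbitrary $\widetilde A_2$-buildings is in \cite{LSW}. Our proof uses no group action, so it covers exotic buildings as well.

In top degree we can let $p$ be arbitrary. Put $d=\vcd_\re(W)$ and let $\Sigma_B$ be the Bestvina realization of an apartment, which has dimension $d$. For a simplex $\tau$ of $\Sigma_B$ put $q_\tau=q_w$, where $w$ is the shortest chamber containing $\tau$. Define
\[
\etop=\inf\Big\{t>0\ \Big|\ \sum_\tau q_\tau^{-t}|z(\tau)|^{1+t}<\infty \text{ for some } 0\neq z\in Z_d^{\mathrm{lf}}(\Sigma_B;\re)\Big\},
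\]
where $Z_d^{\mathrm{lf}}$ denotes locally finite cycles, and set $p_c=1+\etop^{-1}$.

\begin{thm}[Theorem \ref{top} below]\label{introB}
We have $\ell^p\overline{H^d}(X)\neq\{0\}$ for $1<p<p_c$ and $\ell^pH^d(X)=\{0\}$ for $p>p_c$. If $p_c<\infty$, then $\ell^{p_c}H^d(X)\neq\{0\}$. In type PM we have $p_c=1+e_\q(W)^{-1}$, and if this is finite then $\ell^{p_c}\overline{H^d}(X)=\{0\}$.
\end{thm}

That $p_c$ is the threshold for reduced cohomology follows from the averaging method of \cite{LN}. The main point is the vanishing of unreduced cohomology. The theorem also shows that the range in Theorem \ref{introA} is optimal: for every non-affine building of type PM, its conclusion fails at each $p\geq1+e_\q(W)^{-1}$.

The next result identifies $p_c$ for two-dimensional hyperbolic buildings. It was known in the Fuchsian case \cite[Corollary 1.3]{LN}, and the inequality $p_c\leq\Cdim(\partial X)$ is due to Bourdon \cite{Bou16}. Here $\Cdim$ is the Ahlfors-regular conformal dimension.

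\begin{thm}[Theorem \ref{confdim} below]\label{introC}
If $W$ is Gromov-hyperbolic and $\vcd_\re(W)=2$, then
\[
\Cdim(\partial X)=1+\etop^{-1}=\sup\{p>1\mid \ell^p\overline{H^2}(X)\neq\{0\}\}.
\]
\end{thm}

By \cite[Theorem 1.5]{LN}, this number is at least $\Cdim(\partial W)(1+e_\q(W)^{-1})$. So the formula from type PM is false for these buildings whenever $\Cdim(\partial W)>1$. We do not determine the cohomology in degrees below $d$ for $p\geq1+e_\q(W)^{-1}$, nor the reduced cohomology at $p=p_c$ outside type PM.

The proof of Theorem \ref{introA} pushes chains to infinity. As in \cite{Dym,LN}, we fill cycles in an apartment and spread the fillings uniformly over $W$-spheres. Each filling is then summable in the right range, but the resulting operator need not be bounded, because too many fillings travel towards the base chamber. We construct fillings which avoid that direction, in the sense that two Weyl distances have no long common prefix. We then show that this condition makes the operator bounded, with no loss in the exponent. For Theorems \ref{introB} and \ref{introC} we fold cochains into cones pointing away from the base chamber.

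Section 2 contains the combinatorics of walls and the operator estimate. Section 3 proves Theorem \ref{introA}. Sections 4 and 5 prove Theorems \ref{introB} and \ref{introC}, and are independent of Section 3.

\medskip\noindent\textbf{Conventions.} The set $S$ is finite, $W$ is infinite, and $2\leq q_s<\infty$. The numbers $p,r\in(1,\infty)$ satisfy $p^{-1}+r^{-1}=1$, and $0^{-1}=\infty$. Thus $p<1+e_\q(W)^{-1}$ means $r>1+e_\q(W)$. We write $\C$ for the set of chambers, $\delta$ for the Weyl distance, $l$ for the length and $|\cdot-\cdot|$ for the gallery distance. We fix a chamber $o\in\C$. Coefficients are real. Standard facts on buildings and Coxeter groups can be found in \cite{AB,Dav}.

\section{Walls, folds and averaging operators}

We first establish some counting and convexity properties of the weak order. We then use them to bound a kernel on the building.

\subsection{Walls and prefixes}

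For $w\in W$, let $I(w)$ be the set of walls separating $1$ from $w$. We call $u$ a \emph{prefix} of $w$, and write $u\leq w$, if $I(u)\subseteq I(w)$. This is equivalent to $l(w)=l(u)+l(u^{-1}w)$, and $u^{-1}w$ is then a \emph{suffix} of $w$. The set $\Cone(u)=\{w\mid u\leq w\}$ is convex. A wall \emph{cuts} a set if it separates two of its elements. Two walls \emph{cross} if the four intersections of their half-spaces are nonempty. Put $W_{\leq n}=\{w\mid l(w)\leq n\}$. We use three known results.

\begin{itemize}
\item[(W1)] There is an integer $\nu$ bounding the size of every family of pairwise crossing walls \cite{NR}.
\item[(W2)] There is a constant such that any chamber farther than this from a wall is separated from it by another wall. There are finitely many \emph{cone types} $u^{-1}\Cone(u)$ \cite{BH}.
\item[(W3)] Some finite set $\mathcal G\subseteq W$ contains $S$ and is closed under suffixes and under those joins for $\leq$ that exist \cite{DH}.
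\end{itemize}

\begin{lem}\label{count}
For $x\in W$, at most $\nu n$ walls of $I(x)$ cut $W_{\leq n}$, and $x$ has at most $(n+1)^\nu$ prefixes in $W_{\leq n}$.
\end{lem}

\begin{proof}
Two walls of $I(x)$ cross or are nested. By (W1) and Dilworth's theorem, $I(x)$ is a union of $\nu$ nested chains. If $l(w)\leq n$, then $I(w)$ meets each chain in an initial segment of length at most $n$. Both bounds follow.
\end{proof}

For a finite set $Y\subseteq W$ put $I(Y)=\bigcup_{y\in Y}I(y)$. Call $w$ \emph{$Y$-minimal} if, for every $s\in S$ with $ws<w$, the wall between $w$ and $ws$ belongs to $I(Y)$.

\begin{lem}\label{minimal}
Every $w$ has a $Y$-minimal prefix that is separated from $w$ by no wall of $I(Y)$. There are at most $(1+\nu n|Y|)^{|S|}$ $Y$-minimal elements in $W_{\leq n}$.
\end{lem}

\begin{proof}
Allow the moves $w\to ws<w$ across walls outside $I(Y)$. Moving as long as possible proves the first claim.

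Suppose that $w\to ws$ and $w\to wt$ are two allowed moves. Then $wW_{\{s,t\}}$ is finite, and $w$ is its farthest chamber from $1$ and from every $y\in Y$. So $1$ and $y$ have the same projection on this residue, and no wall of $I(Y)$ cuts it. Hence both $ws$ and $wt$ can be moved to its shortest element. By Newman's diamond lemma, each connected component of the graph of moves contains exactly one $Y$-minimal element.

By convexity, these components are the regions into which $I(Y)$ divides $W$. Walls are hyperplanes in the Tits cone, which has dimension $|S|$, and at most $\nu n|Y|$ walls of $I(Y)$ cut $W_{\leq n}$. This gives the stated bound on the number of regions meeting $W_{\leq n}$.
\end{proof}

The following map is a version of the voracious projection of Osajda and Przytycki \cite{OP}.

\begin{lem}\label{pi}
There is a map $\pi:W\to W$ at bounded distance from the identity, with $\pi(1)=1$ and $\pi(w)<w$ for $w\neq1$, whose iterates are uniformly Lipschitz, and such that $|w-v|\leq k$ implies $\pi^k(w)\leq v$.
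\end{lem}

\begin{proof}
Let $x^\flat$ be the largest prefix of $x$ in $\mathcal G$, and put $\pi(w)=w(w^{-1})^\flat$. Write $v\prec w$ if $\pi(w)\leq v\leq w$. In that case $v^{-1}\pi(w)$ is a suffix of $(w^{-1})^\flat$, so it is a prefix of $v^{-1}$ lying in $\mathcal G$. Hence $\pi(v)\leq\pi(w)\leq v$, that is, $\pi(w)\prec v$. Applying this twice shows that $v\prec w$ implies $\pi(v)\prec\pi(w)$.

Since $S\subseteq\mathcal G$, we have $ws\prec w$ whenever $ws<w$. Therefore $\pi^{j+1}(w)\leq\pi^j(ws)\leq\pi^j(w)$ for all $j$, which gives the Lipschitz bound. It also gives $\pi^{j+1}(v)\leq\pi^j(v')$ for any two adjacent chambers $v,v'$. The last claim follows by applying this along a gallery.
\end{proof}

\subsection{Convex sets and slices}

Give the Davis complex $\Sigma$ the cell structure whose cells are the finite cosets $wW_T$. For $N\subseteq W$, let $\Sigma_N$ be the union of the cells contained in $N$.

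\begin{lem}\label{poly}
If $N$ is nonempty and convex, the complex of cellular cochains of polynomial growth on $\Sigma_N$ is exact in positive degrees.
\end{lem}

\begin{proof}
We may assume $1\in N$, so that $N$ is closed under prefixes. Add the elements of $N$ in order of length. Adding $w\neq1$ attaches the polytope $wW_T$, where $T=\{s\mid ws<w\}$, along the contractible union of its faces not containing $w$. So $\Sigma_N$ is contractible.

For a cell $\sigma$, let $N_k(\sigma)$ and $N'_k(\sigma)$ be the convex hulls of $\pi^k(\sigma)$ and of $\pi^k(\sigma)\cup\pi^{k+1}(\sigma)$. These are finite subsets of $N$, and by Lemma \ref{pi} there are finitely many of them up to translation. The acyclic carrier theorem gives chain maps $f_k$ carried by $N_k$, with $f_0=\Id$, and homotopies $H_k$ from $f_k$ to $f_{k+1}$ carried by $N'_k$, with $\|H_k\sigma\|_1$ uniformly bounded.

Let $n$ be the largest length in $\sigma$. For $k\geq n$ both carriers equal $\{1\}$. So $H=\sum_kH_k$ is a chain contraction, and $H\sigma$ has $\ell^1$-norm $O(n+1)$ and support within distance $n+O(1)$ of $1$. The transpose of $H$ preserves polynomial growth.
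\end{proof}

For $T\subseteq S$ let $Z_T=\{w\mid l(tw)>l(w)\text{ for all }t\in T\}$. This is a convex fundamental domain for $W_T$.

\begin{defn}
Let $T$ be spherical. A \emph{$T$-slice} is a pair $(N,U)$ with $U\subseteq T$ and $N$ a nonempty convex subset of $Z_{T\setminus U}$ such that $W_UN=N$.
\end{defn}

For a slice we have $N=W_U(N\cap Z_T)$. The pair $(W,T)$ is a slice. If $(N,U)$ and $(N',U')$ are slices and $N\cap N'\neq\emptyset$, then $(N\cap N',U\cap U')$ is a slice.

\begin{lem}\label{slices}
There is an integer $L$ such that, for every spherical $T$ and every $u\in Z_T$, there are a $T$-slice $(N,U)$ and a prefix $u'\leq u$ with
\[
\Cone(u)\subseteq N\subseteq\Cone(u'),\qquad l(u')\geq l(u)-L.
\]
\end{lem}

\begin{proof}
For $U\subseteq T$ put $k(U)=\max_{a\in W_U}|u-au|$ and $u_U=\pi^{k(U)}(u)$. Let $N_U$ be the convex hull of $W_U\Cone(u)$. For $a\in W_U$, Lemma \ref{pi} gives $u_U\leq au$. A wall of $I(u_U)$ does not cut $W_T$, because $u\in Z_T$. So it separates $a$ from $au$, and therefore separates $1$ from all of $a\Cone(u)$. Thus $N_U\subseteq\Cone(u_U)$.

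If $(N_U,U)$ is not a slice, the wall $M$ of some $t\in T\setminus U$ cuts $\Cone(u_U)$. By convexity this cone contains a chamber adjacent to $M$. As $1$ is also adjacent to $M$, no wall separates $u_U$ from $M$. By (W2), $|u_U-tu_U|$ is bounded by a constant. So $|u-tu|$, and then $k(U\cup\{t\})$, are bounded in terms of $k(U)$ and $(W,S)$. Start from $U=\emptyset$, where $k(U)=0$, and repeat. After at most $|S|$ steps we reach a slice with $k(U)$ bounded independently of $u$.
\end{proof}

\subsection{Folds}

Let $(c_0,\ldots,c_n)$ be a minimal gallery in $\C$ of type $(s_1,\ldots,s_n)$. Its $i$-th step is \emph{outward}, \emph{inward} or a \emph{fold} according as the distance to $o$ increases, decreases or stays constant. Put $w_i=s_1\cdots s_i$ and $x_i=w_i\delta(c_i,o)$, and let $M_i$ be the wall between $w_{i-1}$ and $w_i$. The building axioms give the following:
\begin{itemize}
\item the $i$-th step is outward if and only if $M_i\notin I(x_{i-1})$;
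\item at a fold, $x_i$ is the reflection of $x_{i-1}$ in $M_i$, and otherwise $x_i=x_{i-1}$.
\end{itemize}

Boundedness of the number of folds is a geometric form of the boundedness of Lusztig's $a$-function, proved by Chen and Hu \cite{CH} using families of crossing walls. We include a proof along those lines.

\begin{lem}\label{folds}
A minimal gallery has at most $\nu$ folds.
\end{lem}

\begin{proof}
Identify a unit root with the half-space on which it is positive. For the Tits form, two roots have crossing walls if and only if $|(\gamma,\gamma')|<1$, and are nested if and only if $(\gamma,\gamma')\geq1$. Suppose that the first $i$ steps include $j$ folds. We construct a set $\mathcal B$ of $j$ pairwise crossing roots, each containing $1$ and $x_i$ but not $w_i$. The lemma then follows from (W1).

The set needs no change at a step that is not a fold. Suppose that step $i$ is a fold. Let $\beta$ be the root with wall $M_i$ containing $1$. It contains $w_{i-1}$ and $x_i$, and omits $w_i$ and $x_{i-1}$. For $\gamma\in\mathcal B$ put $\bar\gamma=\gamma-2(\gamma,\beta)\beta$. Both $\gamma$ and $\bar\gamma$ omit $w_{i-1}$ and $w_i$, and both cross $\beta$.

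We may keep $\gamma$ if $x_{i-1}\in\bar\gamma$, which holds when $(\gamma,\beta)\geq0$. We may replace it by $\bar\gamma$ if $1\in\bar\gamma$, which holds when $(\gamma,\beta)\leq0$. Call $\gamma$ \emph{large} if $\bar\gamma$ strictly contains a member of $\mathcal B$; both options are then available. We keep $\gamma$ if $\bar\gamma\in\mathcal B$. Among the other roots, we keep the large ones with $(\gamma,\beta)<0$ and the non-large ones with $(\gamma,\beta)>0$. We replace the rest.

Suppose that $\gamma$ is replaced, $\gamma'$ is kept, and $\bar\gamma$ does not cross $\gamma'$. These two roots are distinct, contain $1$ and omit $w_i$, so they are strictly nested. From $(\bar\gamma,\gamma')\geq1>(\gamma,\gamma')$ we see that $(\gamma,\beta)$ and $(\gamma',\beta)$ have opposite signs. Since no two members of $\mathcal B$ are nested, exactly one of $\gamma,\gamma'$ is large, and neither has its reflection in $\mathcal B$. Our rule then treats them alike, a contradiction. So the new roots cross pairwise, and we add $\beta$ to them.
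\end{proof}

Let $Y_n(x)$ be the set of elements obtained from $x$ by at most $\nu$ operations, each reflecting the current element $y$ in a wall of $I(y)$ that cuts $W_{\leq n}$. By Lemmas \ref{count} and \ref{folds},
\begin{equation}\label{virtual}
|Y_n(x)|\leq(1+\nu n)^\nu,\qquad x_0,\ldots,x_n\in Y_n(x_0).
\end{equation}

\subsection{A bounded kernel}

A pair of chambers $(c,c')$ is \emph{$D$-admissible} if $\delta(c,o)$ and $\delta(c,c')$ have no common prefix of length $D$.

\begin{prop}\label{kernel}
Let $r>1+e_\q(W)$ and let $D,m$ be positive integers. The operator
\[
\mathcal Kf(c')=\sum_{c\,:\,(c,c')\ D\text{-admissible}}(1+|c-c'|)^m\,q_{\delta(c,c')}^{-1}\,f(c)
\]
is bounded on $\ell^r(\C)$. Its norm is bounded in terms of $(W,S)$, $\q$, $r$, $D$ and $m$.
\end{prop}

\begin{proof}
Let $\mathcal K_n$ be the part of $\mathcal K$ with $|c-c'|=n$. We write $P(n)$ for polynomials depending only on the listed data.

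For $x,w\in W$ with $l(w)=n$, write $w=w'w''$, where $w'$ is the $Y_n(x)$-minimal prefix from Lemma \ref{minimal}. Fix a reduced word for $w$ beginning with one for $w'$. A pair $(c,c')$ with $\delta(c,o)=x$ and $\delta(c,c')=w$ is joined by a unique gallery of this type. Its \emph{pattern} is $(x,w,\Phi)$, where $\Phi$ is the set of positions of the folds. There are at most $(n+1)^\nu$ possible sets $\Phi$. The pattern determines the nature of every step, and by \eqref{virtual} all steps after $w'$ are outward.

Let $a$ be the product of the $q_{s_i}$ over outward steps and folds, and $b$ the product over inward steps and folds. For a given pattern, each $c$ is paired with at most $a$ chambers $c'$, and each $c'$ with at most $b$ chambers $c$. Moreover $1\leq b\leq q_{w'}$ and $ab\leq Cq_w$, where $C=\max_sq_s^\nu$. Choose $0<\varepsilon<\min(1,r-1-e_\q(W))$. Considering $r\leq2$ and $r\geq2$ separately, we get
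\begin{equation}\label{ab}
q_w^{-r}ab^{r-1}\leq Cq_w^{1-r}b^{r-2}\leq Cq_{w'}^{-\varepsilon}q_{w''}^{1-r}\leq C\,2^{-\varepsilon n}q_{w''}^{1-r+\varepsilon}.
\end{equation}

We claim that, for fixed $c'$, the admissible pairs $(c,c')$ at distance $n$ have at most $P(n)$ patterns. Put $v=w^{-1}$ and $y=vx$. Applying \eqref{virtual} to a gallery from $c'$ to $c$ gives $y\in Y_n(\delta(c',o))$. Let $v'$ be the $\{y\}$-minimal prefix of $v$ from Lemma \ref{minimal}. The walls between $v$ and $v'$ separate $v$ from both $1$ and $y$. So $v^{-1}v'$ is a common prefix of $w$ and $x$, whence $|v-v'|<D$. There are polynomially many choices for $y$, then polynomially many for $v'$, and then boundedly many for $v$. This proves the claim.

H\"older's inequality, first over patterns and then within each pattern, gives
\[
\|\mathcal K_nf\|_r^r\leq P(n)\sum_c|f(c)|^r\sum_{\text{patterns with }x=\delta(c,o)}q_w^{-r}ab^{r-1}.
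\]
For fixed $x$ there are polynomially many $w'$, by Lemma \ref{minimal}. Also $\sum_{w''}q_{w''}^{1-r+\varepsilon}$ converges. Hence \eqref{ab} gives $\|\mathcal K_n\|^r\leq P(n)2^{-\varepsilon n}$, and $\sum_n\|\mathcal K_n\|<\infty$.
\end{proof}

\section{$\ell^p$-cohomology in all degrees}

We introduce a complex built from the spherical residues and contract it by an operator to which Proposition \ref{kernel} applies. Theorem \ref{introA} then follows by homological algebra.

\subsection{The complex of residues}

For spherical $V\subseteq S$, let $E_V$ be the operator on $\re^\C$ that averages over $V$-residues. It is a noncommutative polynomial in the $E_s$, $s\in V$. Order $S$ and define, with the usual simplicial signs,
\[
F^j=\bigoplus_{V\text{ spherical},\ |V|=j}E_V\re^\C,\qquad(\partial f)_V=\sum_{s\in V}\pm E_Vf_{V\setminus\{s\}} .
\]
We view elements of $F^j$ as functions on spherical residues of rank $j$. For $y\in\C$, let $P_y$ average over the spheres $\{c\mid\delta(y,c)=w\}$. It commutes with each $E_s$, hence with $\partial$.

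Fix a residue $R$ of spherical type $T$ and a chamber $g\in R$. For $U\subseteq T$, let $R_U$ be the $U$-residue of $g$. A chamber $c$ has \emph{coordinates} $y=\proj_Rc$ and $u=\delta(y,c)\in Z_T$. A function $f$ is \emph{$R$-tempered} if
\[
f(c)=q_u^{-1}f_u(y)
\]
for functions $f_u\in\re^R$ that grow at most polynomially in $l(u)$. For $u\in Z_T$ and $s\in S$, either $us\in Z_T$, or $us=tu$ with $t\in T$. In the first case the $s$-panel of $c$ projects to $y$. In the second it projects bijectively onto the $t$-panel of $y$. Hence
\begin{equation}\label{panel}
\sum_{c'\text{ in the $s$-panel of }c}f(c')=
\begin{cases}
q_{\min(u,us)}^{-1}\,\big(f_u(y)+f_{us}(y)\big)&\text{if }us\in Z_T,\\
q_u^{-1}(q_t+1)\,E_tf_u(y)&\text{if }us=tu.
\end{cases}
\end{equation}
So $R$-tempered cochains form a subcomplex of $F^*$. In coordinates, it depends only on the finite building $R$, once $(W,S)$ and $\q$ are fixed. If $R'\subseteq R$ is a residue, then $R'$-tempered functions are $R$-tempered.

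\subsection{Local fillings}

Let $(N,U)$ be a $T$-slice, and let $\widetilde N$ be the set of chambers with coordinates in $R_U\times(N\cap Z_T)$. For every $y\in R_U$ we have
\begin{equation}\label{lift}
\widetilde N=\{c\mid\delta(y,c)\in N\}.
\end{equation}
Let $F(N)$ be the complex of restrictions of $R$-tempered cochains to the spherical residues contained in $\widetilde N$. Put
\[
\St(R_U)=\{\psi\in\re^{R_U}\mid E_t\psi=0\text{ for all }t\in U\}.
\]

\begin{lem}\label{oneslice}
The complex $F(N)$ is exact in positive degrees. Its $0$-cocycles are given by $f_u=(-1)^{l(u)}\psi$ with $\psi\in\St(R_U)$.
\end{lem}

\begin{proof}
For $y\in R_U$, the operator $P_y$ acts on $F(N)$ by $f_u\mapsto P_yf_u$. To $f\in P_yF(N)$ associate the cochain on $\Sigma_N$ whose value on $wW_V$ is the sum of $f_V$ over $\{c\mid\delta(y,c)\in wW_V\}$. This identifies $P_yF(N)$ with the cochains of polynomial growth on $\Sigma_N$. The operator $\partial$ becomes the cellular coboundary, once the usual orientation of each cell is multiplied by $(-1)^{l(w)}$, with $w$ its shortest element. By Lemma \ref{poly}, $P_yF(N)$ is exact in positive degrees.

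On $\re^{R_U}$, the operator $\Theta=\sum_{y\in R_U}P_y$ is a sum of orthogonal projections whose ranges span the space. So it is invertible, and its inverse is a polynomial in $\Theta$. The same polynomial inverts $\Theta$ on $F(N)$. A cocycle $z$ of positive degree is therefore a sum $\sum_yP_y\Theta^{-1}z$ of coboundaries.

The set $N\cap Z_T$ is gallery connected. For $t\in U$ and $u_0\in N\cap Z_T$, a minimal gallery from $u_0$ to $tu_0$ stays in $N$ and crosses only one wall of $W_T$. So $us=tu$ for some $u\in N\cap Z_T$ and $s\in S$. The description of $0$-cocycles now follows from \eqref{panel}.
\end{proof}

\begin{prop}\label{filling}
Let $(N_i,U_i)_{i\in J}$ be finitely many $T$-slices with a common element. Let $F_0$ be the complex of $R$-tempered cochains that vanish on every residue contained in some $\widetilde N_i$. Then $F_0$ is exact in positive degrees.
\end{prop}

\begin{proof}
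For $I\subseteq J$, let $(N_I,U_I)$ be the intersection of the slices indexed by $I$, with $(N_\emptyset,U_\emptyset)=(W,T)$. The Mayer--Vietoris sequence
\[
0\to F_0\to F(W)\to\bigoplus_{|I|=1}F(N_I)\to\bigoplus_{|I|=2}F(N_I)\to\cdots
\]
is exact. Indeed it is exact on each residue, and extension by zero preserves temperedness. By Lemma \ref{oneslice}, $F_0$ thus has the cohomology of the complex of restriction maps
\begin{equation}\label{steinberg}
\St(R)\to\bigoplus_{|I|=1}\St(R_{U_I})\to\bigoplus_{|I|=2}\St(R_{U_I})\to\cdots .
\end{equation}

Extend $\psi\in\St(R_U)$ to $R$ by $y\mapsto(-1)^{l(a)}q_a^{-1}\psi(y')$, where $y'=\proj_{R_U}y$ and $a=\delta(y',y)$. By \eqref{panel} applied to $R_U$, the extension lies in $\St(R)$. Restriction followed by extension is a projection $\Pi_U$ of $\St(R)$, whose image we identify with $\St(R_U)$. On $R_{U'}$, the maps $\proj_{R_U}$ and $\proj_{R_{U\cap U'}}$ agree. Together with transitivity of projections, this gives $\Pi_{U'}\Pi_U=\Pi_{U\cap U'}$.

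So the $\Pi_{U_i}$ commute, and \eqref{steinberg} splits over their joint eigenspaces. Each summand is an eigenspace tensored with the augmented cochain complex of the simplex on $\{i\mid\Pi_{U_i}=1\}$, the empty face being in degree $0$. It is exact in positive degrees.
\end{proof}

\subsection{A bounded homotopy}

Let $\ell^rF^*$ be the subcomplex of $F^*$ with components in $\ell^r(\C)$.

\begin{prop}\label{homotopy}
For $r>1+e_\q(W)$ there are bounded operators $h:\ell^rF^j\to\ell^rF^{j-1}$ such that $\partial h+h\partial=\Id$ in all degrees $j\geq1$. Their norms are bounded in terms of $(W,S)$, $\q$ and $r$.
\end{prop}

\begin{proof}
\emph{Subdivision.} The complex $F^*$ is the chain complex of the simplex with vertex set $S$, with coefficients $E_V\re^\C$ on the face $S\setminus V$ if $V$ is spherical and zero otherwise. Barycentric subdivision replaces $F^{|S|-1-k}$ by
\[
G_k=\bigoplus_{V_0\subsetneq\cdots\subsetneq V_k\subsetneq S,\ V_0\text{ spherical}}E_{V_0}\re^\C .
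\]
The standard chain equivalences and homotopies between a simplex and its subdivision preserve every face. They therefore induce a homotopy equivalence between $F$ and $G$ made of operators $E_V$. It is bounded on $\ell^r$, and it restricts to the coefficient systems of Proposition \ref{filling}. So it suffices to construct $h:G_k\to G_{k+1}$ for $0\leq k\leq|S|-2$.

The finitely supported elements of $G_k$ have a basis of indicator functions $\sigma$, indexed by a flag $V_0\subsetneq\dots\subsetneq V_k$ and a $V_0$-residue $Q$. Let $R(\sigma)\supseteq Q$ be the residue whose type is the largest spherical member of the flag. If $\tau$ occurs in $\partial\sigma$, then $R(\tau)\subseteq R(\sigma)$.

\smallskip\noindent\emph{Bad residues.} Let $R$ have spherical type $T$, and put $g=\proj_Ro$ and $x=\delta(g,o)\in Z_T$. Call a spherical residue $Q'$ \emph{$D$-bad for $R$} if $\delta(g,Q')\subseteq\Cone(u)$ for some prefix $u$ of $x$ of length $D$. Equivalently, $(g,\proj_{Q'}g)$ is not $D$-admissible.

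For each prefix $u$ of $x$ of length $D+L$, take the slice $(N_u,U_u)$ and the prefix $u'$ of Lemma \ref{slices}. All these slices contain $x$. We claim:
\begin{itemize}
\item[(a)] a residue that is $(D+L)$-bad for $R$ lies in some $\widetilde N_u$;
\item[(b)] a residue contained in some $\widetilde N_u$ is $D$-bad for every residue $R'\subseteq R$.
\end{itemize}
Assertion (a) follows from $\Cone(u)\subseteq N_u$. For (b), put $g'=\proj_{R'}o$, and let $y$ be the projection of $g'$ on $R_{U_u}$. Every $c\in\widetilde N_u$ has $\proj_Rc\in R_{U_u}$, so some minimal gallery from $g'$ to $c$ passes through $y$. By \eqref{lift}, $\delta(y,c)\in N_u\subseteq\Cone(u')$. Hence $\delta(g',y)u'$ is a prefix of $\delta(g',c)$ of length at least $D$. It is independent of $c$, and $o\in\widetilde N_u$. This proves (b).

\smallskip\noindent\emph{Induction.} Put $D_k=1+(k+1)L$. For each basis element $\sigma\in G_k$ we construct an $R(\sigma)$-tempered chain $h\sigma$, vanishing on the residues that are $D_k$-bad for $R(\sigma)$, with
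\[
\partial h\sigma=\sigma-h\partial\sigma .
\]
By induction the right side is an $R(\sigma)$-tempered cycle; for $k=0$ it is just $\sigma$. Use the slices above with $R=R(\sigma)$ and $D=D_{k-1}$. By (b), $h\partial\sigma$ vanishes on the residues contained in any $\widetilde N_u$. So does $\sigma$, because $1\neq u'\in Z_T$ implies $\Cone(u')\cap W_T=\emptyset$. Proposition \ref{filling} provides a tempered primitive $h\sigma$ with the same vanishing. By (a) it has the required property.

\smallskip\noindent\emph{Bounds.} In coordinates, the filling problem depends only on the pointed finite building $(R,g)$, the set of prefixes of $x$ of length $D_k$, and the cycle to be filled. The first two data have finitely many isomorphism types. Use the same primitive whenever the same problem occurs. By induction on $k$, only finitely many cycles and primitives then occur. So there are $C$ and $m$, depending only on $(W,S)$ and $\q$, such that every component of $h\sigma$ satisfies
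\[
|h\sigma(Q')|\leq C(1+l(w))^mq_w^{-1},\qquad w=\delta(g,\proj_{Q'}g).
\]
Moreover $h\sigma(Q')=0$ unless $(g,\proj_{Q'}g)$ is $D_k$-admissible. Spherical residues have bounded size, and each chamber lies in boundedly many of them. Proposition \ref{kernel} therefore shows that $h$ is bounded on $\ell^r$. The homotopy identity extends by density.
\end{proof}

\subsection{The decomposition theorem}

The passage from exactness to a decomposition follows the scheme of \cite{DJ,DDJMO}. Note that $A^V=\{0\}$ when $V$ is not spherical.

\begin{thm}\label{decomposition}
Let $1<p<1+e_\q(W)^{-1}$. For spherical $T$, the subspace $A^{>T}$ is closed and has a nonzero closed complement $\widehat A^T$ in $A^T$. There are topological decompositions
\[
A^T=\bigoplus_{V\supseteq T}\widehat A^V,\qquad
\ell^pH^k(X)\cong\bigoplus_{V}H^k(K,K^{S\setminus V};\re)\otimes\widehat A^V,
\]
where $V$ ranges over spherical subsets. The space $\ell^pH^k(X)$ vanishes if and only if $H^k(W;\re W)$ does.
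\end{thm}

\begin{proof}
For $T\subseteq U\subseteq S$, let $\mathcal L(T,U)=\bigoplus_{T\subseteq V\subseteq U}A^V$, with $A^V$ in degree $|V|$ and with differential given by the signed inclusions $A^V\subseteq A^{V\setminus\{s\}}$, $s\notin T$. Call it \emph{split} if it is homotopy equivalent, by bounded maps, to a Banach space placed in degree $|T|$. It is then exact in higher degrees, and the boundaries in $A^T$ form a closed complemented subspace.

We show by induction on $|T|$ that all these complexes are split. The complex $\mathcal L(\emptyset,U)$ is the $\ell^p$-sum, over the $U$-residues, of the duals of their complexes $\ell^rF^*$. If $W_U$ is infinite, it is split by Proposition \ref{homotopy}, since $e_\q(W_U)\leq e_\q(W)$. If $W_U$ is finite, it is split by the Solomon--Tits theorem, since the residues have finitely many isomorphism types.

For $s\in U\setminus T$ there is a degreewise split exact sequence
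\[
0\to\mathcal L(T,U\setminus\{s\})\to\mathcal L(T,U)\to\mathcal L(T\cup\{s\},U)\to0 .
\]
By induction, the first two complexes are equivalent to quotients of $A^T$ by complemented subspaces. The induced map of quotients is onto and has a bounded right inverse. Its mapping cone is therefore equivalent to its kernel, placed in degree $|T|+1$. So the third complex is split.

Taking $U=S$ gives the complements $\widehat A^T$. We prove the first decomposition by descending induction on $T$. Form a complex $\mathcal L'$ like $\mathcal L(T,S)$, with each $A^V$ replaced by the external sum $\bigoplus_{V'\supseteq V}\widehat A^{V'}$. Its homology is $\widehat A^T$, in degree $|T|$. So the summation map $\mathcal L'\to\mathcal L(T,S)$ is an isomorphism on homology. By induction it is bijective in degrees above $|T|$. By the five lemma it is bijective in degree $|T|$, and its inverse is bounded by the open mapping theorem.

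For a simplex $\sigma$ of $K$, let $S(\sigma)$ index the mirrors containing it. The copies of $\sigma$ in $X$ correspond to the $S(\sigma)$-residues. Also $S(\sigma)\subseteq V$ if and only if $\sigma\not\subseteq K^{S\setminus V}$. Hence, as complexes,
\[
\ell^pC^*(X)\cong\bigoplus_{\sigma\subseteq K}A^{S(\sigma)}\cong\bigoplus_VC^*(K,K^{S\setminus V};\re)\otimes\widehat A^V .
\]
This gives the second decomposition.

To see that $\widehat A^T\neq\{0\}$, put $\psi(c)=(-1)^{l(w)}q_w^{-1}$ if $w=\delta(o,c)\in W_{S\setminus T}$, and $\psi(c)=0$ otherwise. Then $\psi\in\ell^r(\C)$ and $E_s\psi=0$ for $s\notin T$. So $\psi$ annihilates $A^{>T}$, while it pairs to $1$ with the indicator of the $T$-residue of $o$.

Finally, $H^k(W;\re W)$ is a direct sum of copies of the groups $H^k(K,K^{S\setminus V};\re)$, in which every spherical $V$ occurs \cite[Section 8.5]{Dav}. This proves the last assertion.
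\end{proof}

\section{Exponent of top $\ell^p$-cohomology for arbitrary buildings}

We now work in degree $d=\vcd_\re(W)$. After recalling the Bestvina realization, we move cochains into cones and use them to invert the coboundary.

\subsection{The Bestvina realization}

Let $B$ be the Bestvina chamber over $\re$ \cite{Bes}, a finite mirrored complex of dimension $d$. Let $X_B$ and $\Sigma_B$ be the corresponding realizations of $\C$ and $W$. The complex $X_B$ has bounded geometry, is uniformly $\re$-acyclic and is quasi-isometric to $X$. So it has the same reduced and unreduced $\ell^p$-cohomology \cite[Theorem 2.3 and Proposition 4.7]{LN}. In type PM we may take $B=K$.

For a simplex $\sigma\subseteq B$, let $S(\sigma)$ index the mirrors containing it. For a simplex $\tau$ of $\Sigma_B$ with shortest chamber $w$, put $l(\tau)=l(w)$ and $q_\tau=q_w$. The retraction $\rho_c:X_B\to\Sigma_B$ induced by $\delta(c,\cdot)$ has $q_\tau$ simplices over $\tau$. Let $\rho_c^*$ spread each coefficient of a chain equally over its fibre. This is a chain map \cite[Section 2.4]{LN}, and
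\[
\|\rho_c^*z\|_r^r=\sum_\tau q_\tau^{1-r}|z(\tau)|^r .
\]
This is the series defining $\etop$, with $t=r-1$. There is a nonzero bounded $d$-cycle on $\Sigma_B$ \cite[Theorem 4.5]{LN}, so $\etop\leq e_\q(W)$.

\subsection{Folding cochains into cones}

\begin{lem}\label{folding}
For $v\in W$ there is a cochain endomorphism $\Phi_v$ of $C^*(\Sigma_B)$ such that:
\begin{enumerate}
\item it is a finite signed sum of translations multiplied by indicator functions;
\item $\Phi_v\theta(\tau)=0$ unless all chambers containing $\tau$ lie in $v^{-1}\Cone(v)$;
\item $\Phi_v\one_\sigma=\one_\sigma$ if $\sigma\subseteq B$ and $v$ is shortest in $vW_{S(\sigma)}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $s\in S$, put $\varphi_s\theta(\tau)=\theta(s\tau)-\theta(\tau)$ if all chambers containing $\tau$ lie in $\Cone(s)$, and $\varphi_s\theta(\tau)=0$ otherwise. The difference $\theta(s\tau)-\theta(\tau)$ vanishes on the wall of $s$, so $\varphi_s$ commutes with the coboundary $\dd$. For a reduced expression $v=s_1\cdots s_k$, put
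\[
\Phi_v\theta(\tau)=(\varphi_{s_1}\cdots\varphi_{s_k}\theta)(v\tau).
\]
Write $v=s_1v'$. Suppose that $s_1\leq w$, and that $v'\leq s_1w$ or $v'\leq w$. Then $v\leq w$: this is immediate in the first case, and follows from the exchange condition in the second. Assertion 2 follows by induction on $k$.

Under the hypothesis of assertion 3, no chamber containing $s_{i+1}\cdots s_k\sigma$ lies in $\Cone(s_i)$. So $\varphi_{s_i}$ sends the indicator of this simplex to that of $s_i\cdots s_k\sigma$, which proves the assertion.
\end{proof}

Fix a finite set $\mathcal V\subseteq W$ of representatives of the cone types. Write a $d$-simplex of $X_B$ as $\tau=c_\tau\sigma$, where $\sigma\subseteq B$ and $c_\tau$ is the chamber containing $\tau$ that is nearest to $o$. Let $v\in\mathcal V$ have the cone type of $\delta(o,c_\tau)$. Then $v$ is shortest in $vW_{S(\sigma)}$. Define a cochain map from $\Sigma_B$ to $X_B$ by
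\[
\Psi_\tau\theta=(\Phi_v\theta)\circ\rho_{c_\tau}.
\]
It satisfies $\Psi_\tau\one_\sigma=\one_\tau$, and it has the following support property.
\begin{itemize}
\item[(S)] If $\Psi_\tau\theta(\tau')\neq0$, then $c_\tau$ lies on a minimal gallery from $o$ to any chamber containing $\tau'$.
\end{itemize}

\subsection{The critical exponent}

\begin{thm}\label{top}
Let $p_c=1+\etop^{-1}$.
\begin{enumerate}
\item If $p<p_c$, then $\ell^p\overline{H^d}(X)\neq\{0\}$.
\item If $p=p_c$, then $\ell^pH^d(X)\neq\{0\}$.
\item If $p>p_c$, then $\ell^pH^d(X)=\{0\}$.
\item In type PM we have $\etop=e_\q(W)$, and $\ell^p\overline{H^d}(X)=\{0\}$ if $p=p_c$.
\end{enumerate}
In particular, $1+\etop=\inf\{r>1\mid\ell^rH_d(X_B)\neq\{0\}\}$.
\end{thm}

\begin{proof}
The dual of $\ell^p\overline{H^d}(X_B)$ is the space $\ell^rH_d(X_B)$ of $d$-cycles in $\ell^r$. For $r>1+\etop$ it contains a nonzero cycle $\rho_o^*z$. This proves 1, and shows that the last statement follows from 1 and 3.

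\smallskip\noindent\emph{Proof of 2.} For $0<\varepsilon<1$ put $\chi(\tau)=\exp(-\varepsilon\, l(\rho_o\tau))$. Since $X_B$ grows at most exponentially, $\chi\in\ell^a$ for some finite $a>r$. Define $r'>r$ by $1/r=1/r'+1/a$, and take a nonzero $d$-cycle $f\in\ell^{r'}$. Then $\chi f\in\ell^r$ and $\|\partial(\chi f)\|_r\leq C\varepsilon\|\chi f\|_r$, with $C$ independent of $\varepsilon$. So $\partial$ is not bounded below on $\ell^rC_d$, and $\dd$ is not onto $\ell^pC^d$.

\smallskip\noindent\emph{Proof of 3.} Put $m=\nu+2$ and, for $d$-cochains on $\Sigma_B$,
\[
\|\eta\|_*^p=\sum_\tau(1+l(\tau))^{mp}q_\tau|\eta(\tau)|^p .
\]
A continuous functional that kills the coboundaries of finitely supported cochains is a cycle $z$ with
\[
\sum_\tau(1+l(\tau))^{-mr}q_\tau\,\big(|z(\tau)|/q_\tau\big)^r<\infty .
\]
Since $q_\tau\geq2^{l(\tau)}$, the ratio $|z(\tau)|/q_\tau$ decays exponentially in $l(\tau)$. Hence $\sum_\tau q_\tau(|z(\tau)|/q_\tau)^{r'}<\infty$ for all $r'>r$. As $r<1+\etop$, this forces $z=0$.

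By the Hahn--Banach theorem, for each $d$-simplex $\sigma\subseteq B$ we can write $\one_\sigma=\dd\theta_\sigma+\eta_\sigma$, with $\theta_\sigma$ finitely supported and $\|\eta_\sigma\|_*$ arbitrarily small. Each $\Phi_v$ is bounded for $\|\cdot\|_*$. So, given $\varepsilon>0$, we may assume $\|\Phi_v\eta_\sigma\|_*\leq\varepsilon$ for all $v\in\mathcal V$ and all $\sigma$. Define operators on $X_B$ by
\[
H\one_\tau=\Psi_\tau\theta_\sigma,\qquad\mathcal E\one_\tau=\Psi_\tau\eta_\sigma\qquad(\tau=c_\tau\sigma).
\]
Then $\dd H=\Id-\mathcal E$. The operator $H$ has bounded coefficients and finite propagation, so it is bounded on $\ell^p$.

Put $n(\tau,\tau')=l(\rho_{c_\tau}\tau')$. By (S) and Lemma \ref{count}, for fixed $\tau'$ there are $O((n+1)^\nu)$ simplices $\tau$ with $n(\tau,\tau')=n$ and $\mathcal E\one_\tau(\tau')\neq0$. H\"older's inequality therefore gives
\[
|\mathcal Ef(\tau')|^p\leq C\sum_\tau(1+n(\tau,\tau'))^{mp}\,|\mathcal E\one_\tau(\tau')|^p\,|f(\tau)|^p,
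\]
with $C$ independent of $\varepsilon$. Summing over $\tau'$ yields $\|\mathcal Ef\|_p^p\leq C\varepsilon^p\|f\|_p^p$. For small $\varepsilon$ the operator $\dd H$ is invertible, so $\dd$ is onto.

\smallskip\noindent\emph{Proof of 4.} Take $B=K$. The $d$-cycles of $\Sigma_B$ are the multiples of a fundamental cycle $z$ with coefficients $\pm1$, so $\etop=e_\q(W)$. We follow \cite[Theorem 3.7]{LN}. Given a nonzero $d$-cycle in $\ell^r$ on $X$, average it over the spheres around a chamber $c$ where it is nonzero. By Jensen's inequality $\rho_c^*z\in\ell^r$, so $\sum_wq_w^{1-r}<\infty$.

The numbers $a_n(t)=\sum_{l(w)=n}q_w^{-t}$ are submultiplicative in $n$, and now $a_n(r-1)<1$ for some $n$. Then $a_n(t)<1$ for some $0<t<r-1$, so $\sum_wq_w^{-t}$ converges. Hence $r-1>e_\q(W)$, that is, $p<p_c$.
\end{proof}

\section{Conformal dimension of two-dimensional hyperbolic buildings}

In this section $W$ is Gromov-hyperbolic and $d=2$. Distances and geodesics are taken in the $1$-skeleton of $X_B$, a hyperbolic graph with boundary $\partial X$. We prove the following theorem by establishing the two inequalities in turn.

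\begin{thm}\label{confdim}
We have $\Cdim(\partial X)=p_c$. Consequently $\ell^p\overline{H^2}(X)\neq\{0\}$ for $p<\Cdim(\partial X)$, and $\ell^pH^2(X)=\{0\}$ if and only if $p>\Cdim(\partial X)$.
\end{thm}

\subsection{Lower bound for the conformal dimension}

The inequality $p_c\leq\Cdim(\partial X)$ comes from \cite{Bou16}. In degree two it has a short proof, which we include.

Choose for each vertex $x$ a point $\xi_x\in\partial X$ in its shadow. If $p>\Cdim(\partial X)$, there is a metric in the conformal gauge of $\partial X$ such that $x\mapsto u(\xi_x)$ has differential in $\ell^p$ for every Lipschitz function $u$. This is Elek's construction; see \cite[Proposition 5.4]{LN}.

\begin{prop}\label{above}
If $p>\Cdim(\partial X)$, then $\ell^p\overline{H^2}(X)=\{0\}$.
\end{prop}

\begin{proof}
It suffices to find an $\ell^p$ primitive of $\one_\tau$ for each triangle $\tau$. By acyclicity, $\one_\tau=\dd\theta$ for some cochain $\theta$. Cover $\partial X$ by finitely many open subsets $O_i$ of $X_B\cup\partial X$ such that geodesics between vertices of $O_i$ stay far from $\tau$. A geodesic triangle is a sum of nearby loops of bounded length. By uniform acyclicity, $\theta$ therefore vanishes on geodesic triangles with vertices in $O_i$. So there is a function $f_i$ on the vertices of $O_i$ whose differences are the integrals of $\theta$ along geodesics. In particular $f_i-f_j$ is a constant $c_{ij}$ on $O_i\cap O_j$.

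Take a Lipschitz partition of unity $(u_i)$ on $\partial X$ with supports in the $O_i$, and put $\phi_i(x)=u_i(\xi_x)$. Extend each $f_i$ by zero. On all but finitely many edges, $\theta-\dd(\sum_i\phi_if_i)$ equals $-\sum_ic_{ij}\dd\phi_i$ for some $j$. It is thus a primitive of $\one_\tau$ in $\ell^p$.
\end{proof}

\subsection{Upper bound for the conformal dimension}

We use combinatorial modulus, which was studied for Coxeter groups in \cite{BK} and for right-angled buildings in \cite{Cla}. Our admissible weights come from the folded primitives of Section 4.

\begin{prop}\label{weights}
Suppose that $\ell^pH^2(X)=\{0\}$ and let $C>0$. There are a number $k_0$ and, for each vertex $x$, a function $\omega_x\geq0$ on the edges of $X_B$ such that:
\begin{enumerate}
\item the sum of $\omega_x^p$ outside the ball of radius $k$ about $x$ tends to $0$ as $k\to\infty$, uniformly in $x$;
\item if an edge path $\gamma$ stays at distance at least $k_0$ from $x$, and its ends are joined by a geodesic passing within $C$ of $x$, then $\sum_\gamma\omega_x\geq1$.
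\end{enumerate}
\end{prop}

\begin{proof}
For each triangle $\sigma\subseteq B$, average an $\ell^p$ primitive of $\one_{o\sigma}$ over the fibres of $\rho_o$. This gives a cochain $\theta_\sigma$ on $\Sigma_B$ with $\dd\theta_\sigma=\one_\sigma$ and $\theta_\sigma\circ\rho_o\in\ell^p$. Put
\[
\omega_x=3\sum_{c}\sum_{v\in\mathcal V}\sum_{\sigma}\big|(\Phi_v\theta_\sigma)\circ\rho_c\big|,
\]
where $c$ ranges over the chambers within a distance $C_1$ of $x$, to be fixed below. Assertion 1 holds because there are boundedly many terms, obtained from finitely many cochains on $\Sigma_B$.

Let $\gamma$ run from $a$ to $b$. Let $\Lambda$ be a geodesic from $a$ to $b$ through a vertex $x'$ within $C$ of $x$. Form the maps $\Psi_\tau$ using a base chamber that contains $x'$, and put $\theta_\tau=\Psi_\tau\theta_\sigma$ for $\tau=c_\tau\sigma$. Thus $\dd\theta_\tau=\one_\tau$. By (S) and the Morse lemma, there is a constant $C_0$, depending only on $X_B$, such that $\theta_\tau$ vanishes on $\Lambda$ unless $\tau$ is within $C_0$ of $\Lambda$.

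Let $\phi$ be the indicator of the vertices that are at most as far from $a$ as $x'$ is. Let $\alpha$ equal $\dd\phi$ on the edges within $C_0+2$ of $\Lambda$, and $0$ elsewhere. Then $\alpha$ is supported at bounded distance from $x'$. For $k_0$ large, we have $\alpha(\gamma)=0$ and $\alpha(\Lambda)=-1$. Also $|\dd\alpha|\leq3$, and $\dd\alpha$ vanishes on the triangles within $C_0$ of $\Lambda$.

Hence the finite sum $\theta=\sum_\tau\dd\alpha(\tau)\theta_\tau$ vanishes on $\Lambda$ and satisfies $\dd\theta=\dd\alpha$. Since $X_B$ is acyclic, $\theta-\alpha$ vanishes on the cycle $\gamma-\Lambda$. This gives $\theta(\gamma)=1$. For $C_1$ large in terms of $C$ and $C_0$ we have $|\theta|\leq\omega_x$, which proves 2.
\end{proof}

We recall a theorem of Carrasco Piaggio \cite{Car}. Let $Z$ be a compact, doubling, uniformly perfect metric space. Fix $\lambda$ large and then $a$ large. Let $Z_j$ be a maximal $a^{-j}$-separated subset, and join two of its points when their balls of radius $\lambda a^{-j}$ meet. For $z\in Z_j$, consider the weights $\omega\geq0$ on $Z_{j+k}$ that have sum at least $1$ along every path from the ball of radius $a^{-j}$ about $z$ to the complement of the ball of radius $2a^{-j}$. Let $M_{p,k}(z)$ be the infimum of $\sum\omega^p$ over these weights. If $\sup_{j,z}M_{p,k}(z)\to0$ as $k\to\infty$, then $\Cdim(Z)\leq p$.

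\begin{proof}[Proof of Theorem \ref{confdim}]
Proposition \ref{above} and Theorem \ref{top} give $p_c\leq\Cdim(\partial X)$. Let $p>p_c$, so that $\ell^pH^2(X)=\{0\}$. Equip $Z=\partial X$ with a visual metric based at a vertex $x_0$, comparable to $a^{-(\cdot|\cdot)/b}$ for some $b>0$. It is doubling by bounded geometry. It is uniformly perfect because it is a union of boundaries of apartments through $x_0$, and $W$ is non-elementary.

For $y\in Z_j$, let $x_y$ be the vertex at distance $\lfloor bj\rfloor$ from $x_0$ on a ray to $y$. Adjacent points of $Z_j$ give vertices at bounded distance, and each vertex comes from boundedly many points of $Z_j$. These bounds are independent of $j$.

Fix $z\in Z_j$ and a simple path in $Z_{j+k}$ as in the definition of $M_{p,k}(z)$, stopped when it first leaves the larger ball. For large $k$, its ends lie within $3a^{-j}$ of $z$ and at distance at least $a^{-j}$ from each other. Join the successive vertices $x_y$ by geodesics. We obtain an edge path at distance at least $bk-C$ from $x_z$, whose ends are joined by a geodesic passing within $C$ of $x_z$. The constant $C$ is independent of $j$, $k$, $z$ and the path.

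Apply Proposition \ref{weights}. Give each $y\in Z_{j+k}$ the total $\omega_{x_z}$-weight of the edges in a ball of fixed, sufficiently large radius about $x_y$. For large $k$ this weight has sum at least $1$ along every path considered, by assertion 2. The sum of its $p$-th powers tends to $0$ uniformly in $j$ and $z$, by assertion 1 and bounded overlap. Hence $\Cdim(\partial X)\leq p$. Letting $p$ decrease to $p_c$ gives the equality, and Theorem \ref{top} gives the remaining assertions.
\end{proof}

\end{document}
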